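\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{enumitem}
\setenumerate[0]{label={\rm(\roman*)},leftmargin=*,itemsep=.2ex}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lim}{Lim}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1. #2}\par\smallskip\noindent\ignorespaces}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Large finite stabilisers in vertex-transitive graphs \\ and the Sims conjecture for arbitrary primitive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

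\begin{document}
\maketitle

\begin{abstract}
We consider groups acting vertex-transitively, with finite vertex stabilisers, on connected graphs of bounded valency. Nothing is assumed about the local action. We show that a large stabiliser always has a non-trivial normal subgroup that is normalised by all nearby conjugates of some element acting non-trivially near the vertex.

It follows that the Sims conjecture holds for every primitive permutation group with finite point stabilisers, of finite or infinite degree. The proof does not use the classification of finite simple groups. It also follows that a non-discrete, compactly generated, simple, totally disconnected locally compact group is never a limit of discrete subgroups.
\end{abstract}

\paragraph*{Keywords.} primitive groups, Sims conjecture, vertex-transitive graphs, locally compact groups, Chabauty topology.
\paragraph*{MSC2020.} 20B15, 20B07, 22D05, 05E18.

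\section{Introduction}

In the 1960s, Charles Sims used orbital graphs to study the point stabilisers of primitive permutation groups \cite{Sim67}. He conjectured that in a finite primitive group with a non-trivial suborbit of length $d$, the order of a point stabiliser is bounded in terms of $d$. John Thompson showed that the stabiliser has a normal $p$-subgroup of bounded index \cite{Tho70}. The conjecture was proved in 1983 by Peter Cameron, Cheryl Praeger, Jan Saxl and Gary Seitz, using the classification of finite simple groups \cite{CPSS83}. To our knowledge, no proof without the classification has been given. The statement also makes sense for infinite primitive groups with finite stabilisers. These were studied by Simon Smith \cite{Smi15}; they include the Tarski monsters, and the proof in \cite{CPSS83} does not apply to them.

Marc Burger and Shahar Mozes brought questions of this kind into the theory of locally compact groups, and introduced universal groups acting on trees \cite{BM00}. Jens Bossaert and Tom De Medts determined when the universal group of a right-angled building is discrete, when it is simple, and when it is primitive on residues \cite{BDM21}. For those groups, primitivity and simplicity both rule out discreteness. One may ask whether a discrete group can at least imitate a non-discrete simple group on arbitrarily large balls. For simple Lie groups, a classical theorem of Hans Zassenhaus shows that no approximation by discrete subgroups exists. In the totally disconnected case, Pierre-Emmanuel Caprace and Adrien Le Boudec proved that a non-discrete compactly generated simple group admitting such an approximation has a compact open pro-$p$ subgroup that is not topologically finitely generated \cite[Theorem~F]{CLB19}. In both problems, then, the difficulty lies with large $p$-groups.

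This paper resolves both problems by means of one theorem on arbitrary vertex-transitive groups. Write $\Gamma_x^{[k]}$ for the pointwise stabiliser of the ball of radius $k$ around $x$. Our main result (Theorem~\ref{thm:main}) is the following.
\begin{quote}\itshape
Let $\Gamma$ be a vertex-transitive group of automorphisms of a connected graph of valency at most $d$. Suppose that $\Gamma_x$ is finite, and sufficiently large in terms of $d$, $r$ and $m$. Then there are an element $z\in\Gamma_x^{[r]}\setminus\Gamma_x^{[r+1]}$ and a non-trivial subgroup of $\Gamma_x^{[m]}$ that is normalised by $\Gamma_x$ and by all conjugates $gzg^{-1}$ with $g\in\Gamma$ and $\dist(x,gx)\leq m$.
\end{quote}
The case $r=0$, $m=1$ gives the Sims conjecture for all primitive groups with finite stabilisers (Corollary~\ref{cor:sims}). Letting $r$ and $m$ grow gives the totally disconnected analogue of Zassenhaus's result (Theorem~\ref{thm:zass}). The proof uses ultrafilters and yields no explicit bound.

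The main new idea is that a sequence of counterexamples converges to a locally compact group together with a module of \emph{linear growth}, and that such a module cannot exist. Several older ideas enter. Lemma~\ref{lem:tw} is a version of the Thompson--Wielandt theorem, and Lemma~\ref{lem:classes} uses a critical pair, as in the amalgam method of David Goldschmidt \cite{Gol80}. Section~\ref{se:large} is an asymptotic counterpart of work of Caprace, Colin Reid and George Willis on locally normal subgroups \cite{CRW17}. The final contradiction combines an approximate form of Willis's tidy subgroups \cite{Wil94} with the idea behind the Mautner phenomenon.

\paragraph*{Outline of the paper.}
Section~\ref{se:prelim} fixes notation. In section~\ref{se:thin}, we state the main theorem and construct a group $G$ and a module $M$ from a sequence of counterexamples. In section~\ref{se:growth}, we show that both have linear growth.

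Section~\ref{se:large} splits $G$ locally into finitely many factors, and section~\ref{se:factor} isolates one of them. In section~\ref{se:ray}, we follow a subspace of commutators along a ray and reach a contradiction. The applications are derived in section~\ref{se:appl}.

\section{Preliminaries, notation, terminology}\label{se:prelim}

Logarithms are to base $2$, and $[a,b]=aba^{-1}b^{-1}$. We fix a non-principal ultrafilter $\omega$ on $\mathbb N$.

\subsection{Graphs}

Every graph $X$ is connected, has valency at most $d$ (where $d\geq2$), and has a base vertex $o$. The group $\Aut(X)$ carries the permutation topology. For $G\leq\Aut(X)$ and $g\in G$ we write $G^{[k]}=G_o^{[k]}$ and $|g|=\dist(o,go)$. The index $|G_o:G^{[k]}|$ is bounded in terms of $d$ and $k$, and
\begin{equation}\label{eq:lip}
gG^{[k+|g|]}g^{-1}\leq G^{[k]},\qquad |G_o:G_o\cap gG_og^{-1}|\leq d^{|g|}.
\end{equation}
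The elements of $G^{[k]}\setminus G^{[k+1]}$ are said to have \emph{depth} $k$.

\begin{lemma}\label{lem:depth}
Let $G$ be vertex-transitive, let $a\in G$ have depth $b$, and let $k\leq b$. Then $hah^{-1}$ has depth $k$ for some $h\in G$ with $|h|\leq b-k$.
\end{lemma}
\begin{proof}
Take a geodesic of length $b+1$ from $o$ to a vertex moved by $a$. Let $h$ send its vertex at distance $b-k$ from $o$ to $o$.
\end{proof}

\subsection{Groups and modules}

Modules are vector spaces over a prime field $\mathbb F_p$. A module for a topological group is \emph{smooth} if every vector has an open stabiliser.

\begin{lemma}\label{lem:transversal}
Let $H$ be a subgroup of a group $G$.
\begin{enumerate}
\item Let $S=S^{-1}$ be invariant under conjugation by $H$, and let $\Sigma\subseteq S$ satisfy $\Sigma H=SH$. Then $H\Sigma\subseteq\Sigma H$ and $\langle S,H\rangle=\bigcup_{k\geq0}\Sigma^kH$.
\item Let $\Sigma$ be finite with $H\Sigma\subseteq\Sigma H$. Let $Y_0$ be a finite $H$-invariant subspace of a $G$-module, and put $Y_{j+1}=Y_j+\sum_{\sigma\in\Sigma}\sigma Y_j$. Then each $Y_j$ is $H$-invariant, and $Y_j\subseteq Y_0+\sum_{\sigma\in\Sigma}(\sigma-1)Y_j$. If $Y_0$ lies in no finite $\langle\Sigma,H\rangle$-invariant subspace, then $\dim Y_j\geq j$ for all $j$.
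\end{enumerate}
\end{lemma}
\begin{proof}
In (i) we have $H\Sigma\subseteq SH=\Sigma H$, so the union is invariant under left multiplication by $H$ and by $S$. The first two claims of (ii) follow by induction. For the last one, note that $Y_{j+1}=Y_j$ makes $Y_j$ invariant.
\end{proof}

We call the $Y_j$ the subspaces \emph{grown from $Y_0$ by $\Sigma$}. If $H$ is open and $S$ is compact, then the set $\Sigma$ in (i) can be taken finite.

\begin{lemma}[Wielandt]\label{lem:wielandt}
Let $P$ and $Q$ be subnormal subgroups of a finite group $F$. If $Q$ is a $p$-group, then it normalises $O^p(P)$. If $Q$ is a direct product of non-abelian simple groups, then it normalises $P$.
\end{lemma}
\begin{proof}
In the first case $Q\leq O_p(F)$. Since $P$ is subnormal of $p$-power index in $PO_p(F)$, we have $O^p(P)=O^p(PO_p(F))$. In the second case, use that a component of $F$ either lies in $P$ or centralises $P$; see \cite[6.5.2]{KS04}.
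\end{proof}

\section{Rigid groups and thin modules}\label{se:thin}

\begin{definition}[rigidity]
Let $r,m\geq0$. A vertex-transitive group $\Gamma\leq\Aut(X)$ with finite vertex stabilisers is \emph{$(r,m)$-rigid} if the following holds for every $z\in\Gamma$ of depth $r$: no non-trivial subgroup of $\Gamma^{[m]}$ is normalised by $\Gamma_o$ and by all conjugates $gzg^{-1}$ with $g\in\Gamma$ and $|g|\leq m$.
\end{definition}

\begin{theorem}[main theorem]\label{thm:main}
There is a function $f$ such that $|\Gamma_o|\leq f(d,r,m)$ for every $(r,m)$-rigid group $\Gamma$ on a connected graph of valency at most $d$.
\end{theorem}

The proof ends in section~\ref{se:ray}. By Lemma~\ref{lem:depth}, an $(r,m)$-rigid group is also $(r+1,m+1)$-rigid, so we may assume $r,m\geq1$. We fix $d$, $r$ and $m$, and put $n=d^{2m+1}$, which bounds the size of a ball of radius $2m$. In the next three lemmas, $\Gamma$ is $(r,m)$-rigid.

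\begin{lemma}\label{lem:sigma}
Let $z\in\Gamma$ have depth $r$. There is a set $\Sigma$ of at most $n$ elements $gz^{\pm1}g^{-1}$, with $|g|\leq m$, such that $\Gamma_o\Sigma\subseteq\Sigma\Gamma_o$ and $\Sigma$ normalises no non-trivial subgroup of $\Gamma^{[m]}$.
\end{lemma}
\begin{proof}
The set $S$ of all elements of this form meets at most $n$ left cosets of $\Gamma_o$. Choose representatives $\Sigma\subseteq S$ and apply Lemma~\ref{lem:transversal}(i). A subgroup of $\Gamma^{[m]}$ normalised by $\Sigma$ lies in the normal core of $\Gamma^{[m]}$ in $\langle S,\Gamma_o\rangle=\langle\Sigma\rangle\Gamma_o$. This core is trivial by rigidity.
\end{proof}

\begin{lemma}\label{lem:tw}
The group $P=\Gamma^{[m+1]}$ is a $p$-group for some prime $p\leq d$.
\end{lemma}
\begin{proof}
First note that a normal subgroup of $\Gamma_x$ contained in $\Gamma_x^{[k]}$ is subnormal in $\Gamma_y$ whenever $\dist(x,y)<k$. Indeed, for a geodesic $x=x_0,\dots,x_t=y$, the groups $\bigcap_{i\geq j}\Gamma_{x_i}^{[1]}$ with $0\leq j\leq t$ form a subnormal chain between the two.

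Assume $P\neq1$. Let $b$ be maximal with $\Gamma^{[b]}\neq1$, and take a minimal normal subgroup of $\Gamma_o$ inside $\Gamma^{[b]}$. Since rigidity is preserved when $m$ increases, we may and do assume throughout that $m\geq r$; thus $b\geq r$. By Lemma~\ref{lem:depth}, the minimal normal subgroup has a conjugate $Q$, by some $h$ with $|h|\leq b-r<b$, that contains an element $z$ of depth $r$. Then $Q$ is subnormal in $\Gamma_o$. For $|g|\leq m$, both $gQg^{-1}$ and $P$ are therefore subnormal in $\Gamma_{go}$.

Let $\Sigma$ be as in Lemma~\ref{lem:sigma}. If $Q$ were non-abelian, then $\Sigma$ would normalise $P$ by Lemma~\ref{lem:wielandt}. So $Q$ is a $p$-group, and $\Sigma$ normalises $O^p(P)$, which must be trivial. Finally, $p\leq d$ because $\Gamma^{[b]}$ embeds in a direct power of $\Sym(d)$.
\end{proof}

\begin{lemma}[small conjugacy classes]\label{lem:classes}
There is a constant $C=C(d,r,m)$ such that, for all $j\geq1$, the elements of $\Gamma^{[r]}$ having at most $2^j$ conjugates under $\Gamma_o$ generate a subgroup $E$ of order at most $2^{Cj}$.
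\end{lemma}
\begin{proof}
Assume $E\neq1$, and let $b\geq r$ be maximal with $E\leq\Gamma^{[b]}$. One of the generators has depth $b$. Conjugating it by Lemma~\ref{lem:depth}, we find an element $z$ of depth $r$ and a vertex $x$ with $\dist(o,x)\leq b$, such that $z$ has at most $2^j$ conjugates under $\Gamma_x$.

Let $\Sigma$ be as in Lemma~\ref{lem:sigma} and let $\sigma=gz^{\pm1}g^{-1}\in\Sigma$. Since $\dist(o,gx)\leq b+m$, the group $E$ fixes a vertex within distance $m$ of $gx$. So $|E:E\cap\Gamma_{gx}|\leq n$, and hence $|E:C_E(\sigma)|\leq n2^j$. On the other hand, $C_E(\Sigma)\cap\Gamma^{[m]}=1$. It follows that $|E|\leq|\Gamma_o:\Gamma^{[m]}|\,(n2^j)^n$.
\end{proof}

\begin{definition}[thin modules]
Let $G\leq\Aut(X)$ be closed. A smooth $G$-module is \emph{thin} if there is a constant $C$ such that, for all $j\geq1$, the vectors whose $G_o$-orbit has size at most $2^j$ span a subspace of order at most $2^{Cj}$.
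\end{definition}

Replacing $G_o$ by an open subgroup of $G_o$ only changes the constant.

\begin{proposition}\label{prop:limit}
Suppose that Theorem~\ref{thm:main} fails for $d,r,m$. Then there are a closed, non-discrete, vertex-transitive group $G\leq\Aut(X)$ and a non-zero thin $G$-module $M$ with the following property.
\begin{itemize}
\item[$(*)$] For each $u\in G$ of depth $r$ there is a set $\Sigma$ of at most $n$ elements $gu^{\pm1}g^{-1}$, with $|g|\leq m$, such that $G_o\Sigma\subseteq\Sigma G_o$ and no non-zero finite subspace of $M$ is $\Sigma$-invariant.
\end{itemize}
\end{proposition}
\begin{proof}
Take rigid groups $\Gamma_i\leq\Aut(X_i)$ whose stabiliser orders tend to infinity. The largest $b_i$ with $\Gamma_i^{[b_i]}\neq1$ then tends to infinity. By Lemma~\ref{lem:tw} we may assume that all $\Gamma_i^{[m+1]}$ are non-trivial $p$-groups for the same $p$. Choose $z_i\in\Gamma_i^{[b_i]}$ of order $p$ in the centre of $\Gamma_i^{[m+1]}$.

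Let $X$ be the component of the base vertex in the ultraproduct of the $X_i$, and let $\boldsymbol\Gamma$ be the stabiliser of $X$ in the ultraproduct of the $\Gamma_i$. Let $G$ be the image and $\mathbf K$ the kernel of $\boldsymbol\Gamma\to\Aut(X)$. The group $G$ is vertex-transitive, and it is closed because ultraproducts are countably saturated. It contains elements of every depth by Lemma~\ref{lem:depth}, so it is not discrete.

The element $(z_i)$ lies in $\mathbf K$ and is centralised by the preimage of $G^{[m+1]}$. Its normal closure $M$ in $\boldsymbol\Gamma$ is thus central in $\mathbf K$, and is a non-zero smooth $\mathbb F_p[G]$-module. Lemma~\ref{lem:classes} shows that $M$ is thin. For $(*)$, lift $u$ to a sequence of elements of depth $r$ and apply Lemma~\ref{lem:sigma} to each term. A finite invariant subspace of $M$ comes from invariant subgroups of $\Gamma_i^{[m]}$, and these are trivial.
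\end{proof}

We fix such $G$ and $M$ until the end of section~\ref{se:ray}.

\section{Linear growth}\label{se:growth}

Put $U_k=G^{[r+k]}$ and $U=U_0$. Let $M_k$ be the space of vectors fixed by $U_k$; it is finite since $M$ is thin. By Lemma~\ref{lem:depth} and $(*)$, the group $U$ acts faithfully on $M$. By compactness we can fix $k_0\geq1$ such that $M_{k_0}\neq0$ and $C_U(M_{k_0})\leq U_1$. The letters $c$ and $C$ denote positive constants that may change from line to line.

\begin{lemma}\label{lem:linear}
For $k\geq1$ we have $\log|U:U_k|\leq Ck$ and $\log|M_k|\leq Ck$.
\end{lemma}
\begin{proof}
Let $Y_k$ be the sum of the spaces $gM_{k_0}$ with $|g|\leq k$. A vector in one of these spaces has a $G_o$-orbit of size at most $d^k|M_{k_0}|$. So $\dim Y_k\leq Ck$ by thinness.

Let $k\geq k_0$. An element $v\in U_k$ preserves each of these spaces and fixes $Y_{k-k_0}$ pointwise. If it fixes $Y_k$ pointwise, then $g^{-1}vg\in U_1$ whenever $|g|\leq k$, so $v\in U_{k+1}$. Extending a basis of $Y_{k-k_0}$ by vectors from the spaces $gM_{k_0}$, we get
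\[\log|U_k:U_{k+1}|\leq(\dim Y_k-\dim Y_{k-k_0})\log|M_{k_0}|.\]
Summation gives the first bound. The second one follows from the first by thinness.
\end{proof}

For $a\in U$, let $C_k(a)$ be the preimage in $U$ of the centraliser of $aU_k$ in $U/U_k$.

\begin{lemma}\label{lem:count}
Let $e\geq1$ and $a\in U\setminus U_e$. There are elements $\sigma_l=f_la^{\pm1}f_l^{-1}$ for $1\leq l\leq n$, with $|f_l|\leq e+m$, that have no common non-zero fixed vector. Moreover, for each $k$ there is a finite $U$-invariant subspace $Y$ such that, for all $H\leq U_{k_0}$,
\[ck-Ce-\log|U:H|\;\leq\;\log|H^Y|\;\leq\;\sum_l\log\nu_l(H)\;\leq\;\sum_l\log\bigl|H:H\cap f_lC_k(a)f_l^{-1}\bigr|.\]
Here $H^Y$ is the group induced by $H$ on $Y$, and $\nu_l(H)$ is the number of distinct restrictions to $Y$ of $H$-conjugates of $\sigma_l$. The constants do not depend on $a$, $e$ or $k$. In particular, there is a constant $c_0>0$ such that
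\begin{equation}\label{eq:class}
\log|U:C_k(a)|\geq c_0k-Ce.
\end{equation}
\end{lemma}
\begin{proof}
Conjugate $a$ to depth $r$ by Lemma~\ref{lem:depth}, and let $\Sigma=\{\sigma_1,\dots,\sigma_n\}$ be given by $(*)$. The spaces $Y_j$ grown from $M_{k_0}$ by $\Sigma$ satisfy $\dim Y_j\geq j$ and $Y_j\subseteq M_{k_0+2mj}$. Let $Y=Y_j$ for the largest $j$ with $k_0+2mj\leq k-e-m$, and let $Y=0$ if there is no such $j$.

All $U$-orbits in $Y$ have size at most $|U:H|\,|H^Y|$, so thinness gives the first inequality. Next, $H$ acts by conjugation on the maps $Y\to M$, and $\nu_l(H)$ is the size of the orbit of $\sigma_l|_Y$. An element of $H$ fixing all these maps acts trivially on $Y_0$, and then by induction on $Y$. This gives the second inequality. The third holds because $f_lU_kf_l^{-1}$ acts trivially on $Y$. For \eqref{eq:class}, take $H=U_{k_0}$ and use \eqref{eq:lip}.
\end{proof}

\section{Large subgroups}\label{se:large}

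We need to handle subgroups whose normaliser has an index that is unbounded, but small compared with the scale of observation. Sequences give a convenient language for this.

A \emph{gauge} is a sequence $e=(e_i)$ of positive integers. Once a gauge is given, numbers, elements, subgroups and subspaces may be sequences indexed by $i$. Operations are performed termwise, and a relation holds if it holds for $\omega$-almost all $i$. Ordinary objects are regarded as constant sequences. The letter $\lambda$ denotes an ordinary positive integer, and $x=O(e)$ means that $|x|\leq\lambda e$ for some $\lambda$.

\begin{definition}[large subgroups]
Let $\G$ be the group of sequences $g$ in $G$ with $|g|=O(e)$. For subgroups $A$ and $B$ of $G$, write $A\preccurlyeq B$ if $\log|A:A\cap B|=O(e)$. A subgroup $A\leq U$ is called
\begin{enumerate}
\item \emph{wide} if $U\preccurlyeq A$;
\item \emph{deep} if $A\leq U_{\lambda e}$ for every $\lambda$;
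\item \emph{large} if it is not deep and $N_U(A)$ is wide.
\end{enumerate}
An element is \emph{deep} if it generates a deep subgroup. For $g\in\G$ we put $g\cdot A=gAg^{-1}\cap U$.
\end{definition}

By \eqref{eq:lip}, conjugation by $\G$ preserves deepness, and $g\cdot H$ is wide if $H$ is. Finite intersections of wide subgroups are wide, and finitely many deep subgroups generate a deep subgroup. A deep constant subgroup is trivial.

\begin{lemma}\label{lem:large}
Let $A$ be large and $A\preccurlyeq B\leq U$. Then $\log|B:B\cap U_k|\geq c_0k-O(e)$, uniformly in $k$. In particular, $A\cap H$ and $g\cdot A$ are large for all wide $H$ and all $g\in\G$.
\end{lemma}
\begin{proof}
The group $A$ contains an element outside some $U_{\lambda e}$, together with its conjugates under $N_U(A)$. So \eqref{eq:class} gives the bound for $A$, and hence for $B$. Thus $B$ is not deep. Now take $B=A\cap H$ and $B=A\cap g^{-1}Ug$.
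\end{proof}

\begin{proposition}\label{prop:abelian}
If $A$ is large, then $[A,A]$ is not deep.
\end{proposition}
\begin{proof}
Suppose that $[A,A]$ is deep. For a quantity $\varphi(k)$ with $|\varphi(k)|\leq Ck+O(e)$, put
\[\Lim\varphi=\lim_{\lambda\to\omega}\,\lim_{i\to\omega}\frac{\varphi_i(\lambda e_i)}{\lambda e_i}.\]
This operation is linear and monotone, and it ignores terms $O(e)$.

For each finite set $\Phi\subseteq\G$ containing $1$, choose a wide subgroup $H_\Phi$ normalising $gAg^{-1}$ for all $g\in\Phi$. Let $A_\Phi$ be the product of the normal subgroups $gAg^{-1}\cap H_\Phi$ of $H_\Phi$. The index of a subgroup in a product of normal subgroups is at most the product of the indices of its intersections with the factors. Hence $A_\Phi\preccurlyeq A_\Psi$ whenever $\Phi\subseteq\Psi$. Let $\varepsilon>0$, and choose $\Phi$ such that $\Lim\log|A_\Phi:A_\Phi\cap U_k|$ is within $\varepsilon$ of its supremum. The supremum is finite by Lemma~\ref{lem:linear}.

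Start with $Z=A\cap H_\Phi$ and run through the factors $B$ of $A_\Phi$, replacing $Z$ by $Z\cap B$ whenever this intersection is not deep. After this step, $[Z,B]$ is deep in either case. The final group $Z$ therefore contains an element $a\in A$ that is not deep and for which $[a,A_\Phi]$ is deep. So $A_\Phi U_k\leq C_k(a)$ for every $k=\lambda e$. Comparing $A_\Phi$ with $A_{\Phi\cup\{g\}}$, we obtain from the choice of $\Phi$ that
\begin{equation}\label{eq:eps}
\Lim\log\bigl|gAg^{-1}:gAg^{-1}\cap C_k(a)\bigr|\leq\varepsilon\qquad\text{for all }g\in\G.
\end{equation}

We now apply Lemma~\ref{lem:count} to $a$, termwise, for two choices of the subgroup. First take $H_l=f_lAf_l^{-1}\cap U_{k_0}$. The last two inequalities and \eqref{eq:eps} give $\Lim\log|H_l^Y|\leq n\varepsilon$. Next take a wide subgroup $H\leq U_{k_0}$ normalising all $f_lAf_l^{-1}$. The $H$-conjugates of $\sigma_l$ lie in $f_lAf_l^{-1}$, so $\log\nu_l(H)\leq\log|H_l^Y|+O(e)$. The first two inequalities now give $c\leq n^2\varepsilon$. This is false for small $\varepsilon$.
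\end{proof}

The intersection of two large subgroups is either large or deep. We say that they \emph{meet} in the first case and are \emph{disjoint} in the second.

\begin{lemma}\label{lem:bounded}
The size of a family of pairwise disjoint large subgroups is bounded, independently of the gauge.
\end{lemma}
\begin{proof}
There is an integer $C_1$ with the following property. If $t\geq1$ and $Z\leq U$ is an ordinary subgroup with $|U:N_U(Z)|\leq2^t$ and $[Z,Z]\leq U_{C_1t}$, then $Z\leq U_t$. Indeed, counterexamples for $C_1=1,2,\dots$ would contradict Proposition~\ref{prop:abelian}.

Let $A_1,\dots,A_s$ be pairwise disjoint. After intersecting them with a wide subgroup that normalises all of them, we may assume that $[A_\alpha,A_\beta]$ is deep for $\alpha\neq\beta$. Put $t=\lambda e$ with $\lambda$ large. The images of the $A_\alpha$ in $U/U_{C_1t}$ commute pairwise. The preimage $Z_\alpha$ in $A_\alpha$ of the centre of the image of $A_\alpha$ lies in $U_t$, by the choice of $C_1$. The product of the images maps onto $\prod_\alpha A_\alpha/Z_\alpha$. By Lemmas~\ref{lem:linear} and~\ref{lem:large}, it follows that $s(c_0t-O(e))\leq CC_1t$. Letting $\lambda$ grow gives $s\leq CC_1/c_0$.
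\end{proof}

\begin{definition}[frames]
A \emph{frame} is a family $(A_\alpha)_{\alpha\in I}$ of pairwise disjoint large subgroups whose size is the largest that occurs for any gauge.
\end{definition}

\begin{lemma}\label{lem:frame}
Let $(A_\alpha)_{\alpha\in I}$ be a frame.
\begin{enumerate}
\item Every large subgroup meets some $A_\alpha$, and any two large subgroups of one $A_\alpha$ meet.
\item There is a homomorphism $\pi\colon\G\to\Sym(I)$ such that $g\cdot A_\alpha$ meets $A_\beta$ if and only if $\beta=\pi(g)\alpha$. We denote its kernel by $\G^0$.
\item Let $\K_\alpha$ be the set of $a\in\G^0$ such that $[a,B]$ is deep for some large $B\leq A_\alpha$. The $\K_\alpha$ are subgroups, and $g\K_\alpha g^{-1}=\K_{\pi(g)\alpha}$. An element of $U$ lying in every $\K_\alpha$ is deep.
\item Every element of $\pi(\G)$ is the image of some $h$ with $|h|\leq|I|!$.
\end{enumerate}
\end{lemma}
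\begin{proof}
Part (i) follows from maximality. By Lemma~\ref{lem:large}, the property that any two large subgroups meet passes from $A_\alpha$ to $g\cdot A_\alpha$. On the large subgroups with this property, meeting is a $\G$-invariant equivalence relation, and the $A_\alpha$ represent its classes. This gives (ii) and the first assertion of (iii).

Suppose that $a\in U$ is not deep and that $[a,B_\alpha]$ is deep for large subgroups $B_\alpha\leq A_\alpha$. Let $H$ be a wide subgroup normalising all $B_\alpha$. The $H$-conjugates of $a$ generate a large subgroup $A$, and each $[A,B_\alpha]$ is deep. By (i), some $A\cap B_\alpha$ is large. This contradicts Proposition~\ref{prop:abelian} and proves (iii).

For (iv), let $g\in\G$, choose $\lambda\geq|I|!$ with $|g|\leq\lambda e$, and put $S_i=\{h\in G:|h|\leq\lambda e_i\}$. There is an integer $\lambda'$ such that, for almost all $i$, every $h\in S_i$ admits a permutation $\pi_i(h)$ with
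\[hA_{\alpha,i}h^{-1}\cap A_{\pi_i(h)\alpha,i}\not\leq U_{\lambda'e_i}\qquad\text{for all }\alpha.\]
Otherwise a diagonal choice would give an element of $\G$ violating (ii). For every sequence $h$ with $h_i\in S_i$, we then have $\pi_i(h_i)=\pi(h)$ for almost all $i$. Consequently, for almost all $i$, we have $\pi_i(hh')=\pi_i(h)\pi_i(h')$ whenever $h,h',hh'\in S_i$; a sequence of exceptions would contradict (ii).

If $|g_i|\geq1$, write $g_i$ as a product of $|g_i|$ elements $h$ with $|h|\leq1$. Since $\Sym(I)$ has order $|I|!$, we can delete all but at most $|I|!$ of the factors without changing the image under $\pi_i$.
\end{proof}

The next result shows that frames come from ordinary subgroups of $G$.

\begin{proposition}[factors]\label{prop:factors}
There are an open subgroup $V\leq U$ and ordinary subgroups $N_\alpha\leq G$, for $\alpha\in I$, with the following properties, where $L_\alpha=N_\alpha\cap V$.
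\begin{enumerate}
\item The $N_\alpha$ are permuted by conjugation in $G$. Each is normalised by $V$ and by all the others.
\item The $L_\alpha$ are closed and commute pairwise. If $\beta\neq\alpha$, then every element of $N_\alpha$ centralises an open subgroup of $L_\beta$.
\item The $L_\alpha$ form a frame for every gauge.
\end{enumerate}
\end{proposition}
\begin{proof}
Take a frame $(A_\alpha)$ for some gauge, and put $t=|I|!$. Let $H\leq U_t$ be a wide subgroup normalising all $A_\alpha$, and choose $a_\alpha\in A_\alpha\cap H$ not deep. Then $a_\alpha\in\K_\beta$ for $\beta\neq\alpha$, because $[a_\alpha,A_\beta\cap H]\leq A_\alpha\cap A_\beta$. By Lemma~\ref{lem:depth}, some $\G$-conjugate of $a_\alpha$ lies in $U_t\setminus U_{t+1}$. By Lemma~\ref{lem:frame}(iv), some $\G^0$-conjugate lies in $U\setminus U_{2t+1}$. Replace $a_\alpha$ by this conjugate, and let $u_\alpha\neq1$ be its $\omega$-limit in the compact group $U$.

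The constant sequences in $U\cap\G^0$ form a subgroup of finite index in $U$. Its closure $V$ is open. If $v$ is such a constant sequence and $\alpha\neq\beta$, then $[a_\alpha,va_\beta v^{-1}]$ lies in every $\K_\gamma$, so it is deep. Hence $[u_\alpha,vu_\beta v^{-1}]=1$. The subgroups $L'_\alpha=\langle vu_\alpha v^{-1}:v\in V\rangle$ therefore commute pairwise. They are large for every gauge, and disjoint by Proposition~\ref{prop:abelian}. So they form a frame.

Now define $\G^0$ and $\K_\beta$ using this new frame, so that $V\leq\G^0$. Let $N_\alpha$ consist of the constant sequences in $\G^0$ that lie in $\K_\beta$ for all $\beta\neq\alpha$. Lemma~\ref{lem:frame}(iii) gives (i), and also $N_\alpha\cap N_\beta\cap U=1$ for $\alpha\neq\beta$. As $[N_\alpha,N_\beta]\leq N_\alpha\cap N_\beta$, both commutation statements in (ii) follow. We have $L'_\alpha\cap V\leq L_\alpha$. Thus $L_\alpha$ is the centraliser in $V$ of the groups $L'_\beta\cap V$ with $\beta\neq\alpha$, and is closed. Finally, the $L_\alpha$ are non-trivial, normal in $V$, and intersect trivially in pairs, which gives (iii).
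\end{proof}

From now on we always use the frame $(L_\alpha)$. A large subgroup is \emph{essential} if it meets every $L_\alpha$. By Lemma~\ref{lem:frame}, the essential subgroups are closed under finite intersections and under $A\mapsto g\cdot A$.

\begin{proposition}\label{prop:fixed}
If $A$ is essential and $k_i/e_i\to\infty$, then $\lim_\omega k_i^{-1}\log|C_{M_{k_i}}(A_i)|=0$.
\end{proposition}
\begin{proof}
Consider the subspaces $W$ that lie in some $M_{k+\lambda e}$ and are fixed pointwise by some essential subgroup. This collection is closed under finite sums and under the action of $\G$. By Lemma~\ref{lem:linear}, the numbers $\|W\|=\lim_\omega k_i^{-1}\log|W_i|$ are bounded. Choose $W$ with $\|W\|$ within $\varepsilon$ of their supremum. Then $\|W/(W\cap fW)\|\leq\varepsilon$ for all $f\in\G$.

Let $a\in U$ fix $W$ pointwise without being deep, and take $f_1,\dots,f_n$ from Lemma~\ref{lem:count}. Then $\bigcap_lf_lW=0$, so $\|W\|\leq n\varepsilon$. As $\varepsilon$ is arbitrary, the supremum is zero.
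\end{proof}

Taking $e=1$, we see that a constant essential subgroup cannot fix pointwise a sequence of subspaces $Y_j\subseteq M_{Cj}$ with $\dim Y_j\geq j$.

\section{Reduction to one factor}\label{se:factor}

We return to ordinary elements and subgroups. Fix $\alpha\in I$, and write $N=N_\alpha$ and $L=L_\alpha$.

\begin{lemma}\label{lem:effective}
Let $1\neq v\in L$. Then finitely many conjugates of $v$, by elements normalising $N$, generate a group with an infinite orbit on $M$.
\end{lemma}
\begin{proof}
Apply $(*)$ to a conjugate of $v$ of depth $r$. Every element of the resulting set $\Sigma$ lies in exactly one $N_\beta$. Put $\Lambda_\beta=\langle\Sigma\cap N_\beta\rangle$. If some $\Lambda_\beta$ has an infinite orbit, then a conjugate of it is as required.

Suppose that all orbits of all $\Lambda_\beta$ are finite. For each $t$, the space $M_t$ then lies in a finite $\Lambda_\beta$-invariant subspace $F_\beta$. As $t$ grows, the open subgroup $C_U(F_\beta)$ becomes arbitrarily small. Once its conjugates by $\Sigma^{\pm1}$ lie in $U$, it is normalised by $\Lambda_\beta$. For large $t$, the group $D_\beta=C_U(F_\beta)\cap N_\beta$ is therefore open in $L_\beta$, normalised by $\Lambda_\beta$, and centralised by the other $\Lambda_\gamma$. The product of the $D_\beta$ is essential, is normalised by $\Sigma$, and fixes $M_t$ pointwise. So it fixes all spaces grown from $M_t$ by $\Sigma$. This contradicts Proposition~\ref{prop:fixed}.
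\end{proof}

The following proposition collects everything needed for the final argument.

\begin{proposition}\label{prop:data}
There are a compact open subgroup $V_0$, open normal subgroups $V_0\geq V_1\geq\cdots$ of $V_0$, and elements $u$ and $g_0=1,g_1,g_2,\dots$ of $G$ with the properties below. Here $W_k$ is the space of vectors fixed by $V_k$, and we write $V_k(t)=g_tV_kg_t^{-1}$ and $W_k(t)=g_tW_k$.
\begin{enumerate}
\item $V_{k+|s-t|}(s)\leq V_k(t)$ for all $k,s,t$, and all $V_0(t)$ have the same Haar measure.
\item $\log|V_0:V_k|+\log|W_k|\leq Ck$ for $k\geq1$.
\item $u\in V_{t+1}(t)$ for all $t\geq0$, but $u\notin V_2$. Moreover, $\log|(u-1)W_j|\geq cj$ for all large $j$.
\item For each $\eta>0$ there is $\delta>0$ such that the following holds whenever $1\leq e\leq\delta k$. If $A\leq V_1$ satisfies $A\not\leq V_e$ and $|V_0:N_{V_0}(A)|\leq2^e$, then $\log|C_{W_k}(A)|\leq\eta k$.
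\end{enumerate}
\end{proposition}
\begin{proof}
There are four steps.

\step1{There are a finite set $\Sigma_1\subseteq N$ and an integer $t_1$ such that each non-trivial element of $L$ is conjugate under $O_1=\langle\Sigma_1,V\rangle$ into the compact set $\mathcal C=L\setminus U_{t_1}$.}
By Lemmas~\ref{lem:effective} and~\ref{lem:transversal}, there is a finite set $\Sigma_1\subseteq N$ of conjugates of elements of $L$ such that $V\Sigma_1\subseteq\Sigma_1V$ and $O_1$ has an infinite orbit on $M$. Take $t_1$ so large that this orbit meets $M_{t_1}$, that $U_{t_1}$ and its conjugates by $\Sigma_1^{\pm1}$ lie in $V$, and that $\Sigma_1$ centralises $L_\beta\cap U_{t_1}$ for $\beta\neq\alpha$.

The normal core of $U_{t_1}$ in $O_1$ fixes the spaces grown from $M_{t_1}$ by $\Sigma_1$, so it is not essential. It contains $L_\beta\cap U_{t_1}$ for $\beta\neq\alpha$, and hence intersects $L$ trivially. Thus every non-trivial element of $L$ has an $O_1$-conjugate outside $U_{t_1}$. If the conjugating word in $\Sigma_1^{\pm1}\cup V$ is as short as possible, this conjugate still lies in $V\cap N=L$.

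\step2{We construct $V_k$ such that each $v\in\mathcal C$ satisfies $\liminf_j j^{-1}\log|(v-1)W_j|>0$.}
For a finite set $F$ of elements normalising $N$, put
\[S_v=\{wgv^{\pm1}g^{-1}w^{-1}:w\in V,\ g\in F\}.\]
The group $\langle S_v,V\rangle$ is a locally constant function of $v$. By Lemma~\ref{lem:effective} and compactness, we can choose $F$ and $t_2$ such that, for every $v\in\mathcal C$, this group has an infinite orbit meeting $M_{t_2}$.

The union $S$ of the sets $g^{-1}S_vg$, for $g\in F$ and $v\in\mathcal C$, is a compact subset of $N$. By Lemma~\ref{lem:transversal} there is a finite symmetric set $\Sigma\subseteq N$, containing $1$ and $\Sigma_1$ and consisting of conjugates of elements of $L$, such that $S\subseteq\Sigma V$ and $V\Sigma\subseteq\Sigma V$. Let $V_0\leq U_{t_1}$ be an open normal subgroup of $V$ that fixes $g^{-1}M_{t_2}$ pointwise for all $g\in F$. Put
\[O=\langle\Sigma,V\rangle,\qquad V_k=\bigcap_{g\in\Sigma^k}gV_0g^{-1}.\]
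Then $V_k$ is normal in $V$, and $V_{k+1}=\bigcap_{\sigma\in\Sigma}\sigma V_k\sigma^{-1}$. Also $U_{Ck}\leq V_k$ for $k\geq1$, so (ii) follows from Lemma~\ref{lem:linear}.

Given $v\in\mathcal C$, take a finite set $\Sigma_v\subseteq S_v$ with $\Sigma_vV=S_vV$, and grow $Y_j$ from $M_{t_2}$ by $\Sigma_v$. Since $Y_j$ is $V$-invariant, Lemma~\ref{lem:transversal}(ii) shows that for each $j$ there is $g\in F$ with
\[|\Sigma_v|\dim(v-1)g^{-1}Y_j\geq j-\dim M_{t_2}.\]
The choices of $\Sigma$ and $V_0$ ensure that $g^{-1}Y_j\subseteq W_j$. This proves the claim.

\step3{Properties {\rm(i)} and {\rm(iii)}.}
If $V_k=V_{k+1}$, then $V_k$ is an open normal subgroup of $O$ inside $U_{t_1}$, contrary to Step~1. So $V_k\neq V_{k+1}$ for all $k$. For $k\geq1$, an element of $V_k\setminus V_{k+1}$ is conjugated into $V_{k-1}$ by every element of $\Sigma$, and into $V_{k-1}\setminus V_k$ by at least one. By compactness of $V_1\setminus V_2$ and finiteness of $\Sigma$, we find $u\in V_1\setminus V_2$ and products $g_t=\sigma_1\cdots\sigma_t$ of elements of $\Sigma$ such that $g_t^{-1}ug_t\in V_{t+1}$ for all $t$. Each element of $\Sigma$ lies in a compact subgroup, so conjugation by it preserves Haar measure. This gives (i).

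The element $u$ does not centralise $\Sigma$, as it would otherwise lie in every $V_k$. So $[u,\sigma]\neq1$ for some $\sigma\in\Sigma$, and this commutator lies in $V_0\cap N\leq L$. By Step~1, some $v\in\mathcal C$ is a product of two $O$-conjugates of $u^{\pm1}$. Hence $\log|(v-1)W_j|\leq2\log|(u-1)W_{j+C}|$, and (iii) follows from Step~2.

\step4{Property {\rm(iv)}.}
If it fails for some $\eta$, we obtain sequences $e$, $k$ and $A$ of counterexamples with $k_i/e_i\to\infty$. Then $A$ is large for the gauge $e$. For a large constant $t$, the group $B=\prod_{\beta\neq\alpha}(L_\beta\cap U_t)$ is normal in $V$, lies in $V_0$ and is centralised by $\Sigma$. It therefore lies in every $V_k$. If $A$ meets $L$, then $AB$ is essential and fixes $C_{W_k}(A)\subseteq M_{Ck}$ pointwise, contrary to Proposition~\ref{prop:fixed}.

So $A\cap L$ is deep, and hence so is $[A,L\cap N_U(A)]$. Since $O$ normalises every $N_\beta$, the sequences in $O$ that belong to $\G$ lie in $\G^0$. Thus $A\leq\K_\alpha$. Conjugating an element of $A\setminus V_e$ by an element of $\Sigma^e$, we obtain $a\in\K_\alpha$ with $a\in V_1\setminus V_2$. For $\sigma\in\Sigma$, the commutator $[a,\sigma]$ lies in $\K_\alpha$. It also lies in $L$, hence in all other $\K_\beta$. By Lemma~\ref{lem:frame}(iii) it is deep. The $\omega$-limit of $a$ is therefore an element of $V_1\setminus V_2$ centralising $\Sigma$, which is impossible.
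\end{proof}

\section{Dynamics along a ray}\label{se:ray}

We now show that the properties in Proposition~\ref{prop:data} are contradictory. The point is that the space $(u-1)W_j$ hardly moves along the sequence $(g_t)$, whereas the groups $V_0(t)$ move at positive speed.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $V_0[s,t]$ be the intersection of the groups $V_0(x)$ for $x$ between $s$ and $t$ inclusive, and put $\rho(s,t)=\log|V_0(s):V_0[s,t]|$. Let $\mu$ be the Haar measure with $\mu(V_0)=1$, so that $\rho(s,t)=-\log\mu(V_0[s,t])$. Compact open subgroups $P$ and $P'$ satisfy $\mu(PP')=\mu(P)\mu(P')/\mu(P\cap P')$. It follows that
\[\rho(x,z)\leq\rho(x,y)+\rho(y,z)\qquad\text{for }x\leq y\leq z.\]
Let $E_j$ be the span of the vectors whose $V_0$-orbit has size at most $2^j$, and put
\[h(t)=\log|V_0:V_t|+\log|W_t|.\]
We now fix $C\geq1$ such that $h(j)\leq Cj$ and $\log|E_j|\leq Cj$ for all $j\geq1$. Then also $\rho(t,t+1)\leq C$. The labels (i)--(iv) refer to Proposition~\ref{prop:data}.

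\step1{We have $\liminf_T\rho(0,T)/T>0$.}
The group $A=V_1\cap V_T(T)$ contains $u$, so $A\not\leq V_2$. It is normalised by $V_0[0,T]$. It fixes $W_T(T)\subseteq W_{2T}$ pointwise, and $\log|W_T|\geq cT$ for large $T$ by (iii). Applying (iv) with $\eta=c/3$ gives $\max(2,\lceil\rho(0,T)\rceil)>2\delta T$, as required.

From now on we fix $c\leq1$ such that $\rho(0,T)\geq cT$ and $\log|(u-1)W_T|\geq cT$ for all large $T$.

\step2{Let $R=(u-1)W_j$. For every $t$, each vector of $R$ has a $V_0(t)$-orbit of size at most $2^{h(t+j)-h(t)}$.}
Let $v\in W_j$ and $w\in V_0(t)$. We have $u\in V_t(t)$ and $v\in W_{t+j}(t)$. The vector
\[w(u-1)v=(wuw^{-1}-1)wv\]
depends only on the class of $wuw^{-1}$ in $V_t(t)/V_{t+j}(t)$ and on the class of $wv$ in $W_{t+j}(t)/W_t(t)$. This gives the bound.

\step3{The choice of scales.}
Put $\kappa=c/(4C)$, fix an integer $D\geq2C/\kappa$, and let $\psi(j,k)=\log|E_{Dj}\cap W_k|$. This is non-decreasing in $k$ and at most $CDj$. To each power of two $B$ we attach the following numbers, in this order:
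\begin{itemize}
\item a power of two $J\geq1/\delta$, where $\delta$ is given by (iv) for $\eta=c/(5B)$;
\item a power of two $Q\geq2$ such that every colouring of the pairs from a set of size at least $\kappa Q/2$, with at most $(8CBJ/c+1)^2$ colours, has a monochromatic triangle (Ramsey's theorem);
\item $\tau=\kappa c/(16Q)$ and $K=\lceil C\tau^{-1}\log Q\rceil$.
\end{itemize}
For powers of two $e\leq T$, put
\[a_T(e)=\frac1T\sum_{0\leq i<T/e}\rho\bigl(ie,(i+1)e\bigr).\]
This lies in $[0,C]$ and is non-increasing in $e$. Hence, for each $T$, there are at most $K$ values of $e$ with $Qe\leq T$ and $a_T(e)-a_T(Qe)>\tau$.

We claim that for some $B$ there are arbitrarily large powers of two $j$, and powers of two $T\geq Qj$, such that $k=Bj$ and $e=j/J$ satisfy
\begin{equation}\label{eq:scales}
\psi(j,2T)\leq\psi(j,k)+cj/4\qquad\text{and}\qquad a_T(e)-a_T(Qe)\leq\tau.
\end{equation}
To see this, fix an integer $q>4CD/c$ and define
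\[B_0=1,\qquad\ell_i=q\bigl(K(B_i)+1\bigr),\qquad B_{i+1}=2^{\ell_i+1}Q(B_i)B_i.\]
For every $j$ there is some $i<q$ with $\psi(j,B_{i+1}j)\leq\psi(j,B_ij)+cj/4$. So for one value of $i$, this inequality holds for a set of exponents $\log j$ of upper density at least $1/q$. Put $B=B_i$. Arbitrarily far out, there are intervals of $\ell_i$ consecutive exponents containing more than $K$ members of this set. Take such an interval, with largest member $b$, and put $T=2^bQ$. Every $j$ with exponent in the interval satisfies $Qj\leq T$ and $2T\leq B_{i+1}j$. Thus more than $K$ of them satisfy the first inequality in \eqref{eq:scales}, and one of these satisfies the second as well. This proves the claim.

We fix such $B$, $j$, $T$, $k$ and $e$. We take $j$ large enough for the estimates at the end of Step~1 to apply, and so that $ce/8>\log|V_0:V_1|$.

\step4{The choice of three points.}
Call a multiple $y$ of $e$ in $[0,T)$ \emph{good} if
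\[\rho(y,y+e)\geq ce/2\qquad\text{and}\qquad h(y+j)-h(y)\leq Dj.\]
The numbers $\rho(y,y+e)$ are at most $Ce$ and have sum at least $cT$. So a proportion at least $2\kappa$ of the multiples satisfy the first condition. The numbers $h(y+j)-h(y)$ are non-negative and have sum at most $(j/e)h(T+j)\leq2CjT/e$. So a proportion at most $2C/D\leq\kappa$ violate the second. The good points therefore have proportion at least $\kappa$.

Divide $[0,T]$ into segments of length $Qe$. The \emph{defect} of a segment is the sum of $\rho$ over its $Q$ blocks of length $e$, minus the value of $\rho$ on the whole segment. The defects are non-negative, and their sum is at most $\tau T$ by \eqref{eq:scales}. Hence a proportion at most $8\tau Q/c=\kappa/2$ of the segments have defect greater than $ce/8$. So some segment has defect at most $ce/8$ and contains at least $\kappa Q/2$ good points.

For distinct good points $s$ and $t$ of this segment, let $\iota(s,t)$ be the logarithm of the order of the image of $V_0[s,t]$ in $V_0(s)/V_k(s)$. Then $0\leq\iota(s,t)\leq Ck=CBJe$. Colour the pair $s<t$ by the integer parts of $8\iota(s,t)/(ce)$ and $8\iota(t,s)/(ce)$. A monochromatic triangle $x<y<z$ exists by the choice of $Q$. Each of the three numbers
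\begin{equation}\label{eq:three}
\iota(x,y)-\iota(x,z),\qquad\iota(z,y)-\iota(z,x),\qquad\rho(x,y)+\rho(y,z)-\rho(x,z)
\end{equation}
is then at most $ce/8$. For the last one, note that subadditivity bounds it by the defect of the segment.

\step5{The contradiction.}
Let $t$ be a good point. By Step~2 and (i), the space $R$ lies in $g_t(E_{Dj}\cap W_{2T})$. By \eqref{eq:scales}, it follows that $\log|R:R\cap W_k(t)|\leq cj/4$. Hence
\[W=R\cap W_k(x)\cap W_k(y)\cap W_k(z)\qquad\text{satisfies}\qquad\log|W|\geq cj/4>\eta k.\]
The group $\Omega=\langle V_k(x),V_k(z)\rangle$ fixes $W$ pointwise and is normalised by $V_0[x,z]$. Put
\[A=\Omega\cap V_1(y),\qquad H=\bigl(\Omega\cap V_0(y)\bigr)V_0[x,z].\]
Then $H$ is a subgroup of $V_0(y)$ that normalises $A$. It contains the subgroups
\[P=\bigl(V_k(x)\cap V_0[x,y]\bigr)V_0[x,z]\qquad\text{and}\qquad P'=\bigl(V_k(z)\cap V_0[y,z]\bigr)V_0[x,z].\]
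The logarithms of their indices in $V_0[x,y]$ and $V_0[y,z]$ are the first two numbers in \eqref{eq:three}, and $P\cap P'=V_0[x,z]$. So $-\log\mu(PP')$ is the sum of the three numbers in \eqref{eq:three}, and
\[\log|V_0(y):H|\leq3ce/8\leq e.\]

Suppose that $A\leq V_e(y)$. Since $y+e\leq z$, the subgroup $AV_0[x,z]$ then lies in $V_0[y,y+e]$. Its index in $H$ is at most $|V_0:V_1|$. So $\rho(y,y+e)<ce/2$, although $y$ is good. We conclude that $A\not\leq V_e(y)$.

As $e\leq\delta k$, property (iv) applies to $g_y^{-1}Ag_y$ and gives $\log|W|\leq\eta k$. This contradiction shows that the pair $(G,M)$ of Proposition~\ref{prop:limit} does not exist, and the theorem follows.
\end{proof}

\section{Primitivity and approximation by discrete subgroups}\label{se:appl}

The Sims conjecture uses only a small part of primitivity.

\begin{theorem}\label{thm:localsims}
Let $H$ be a finite subgroup of an arbitrary group $\Gamma$. Assume that $N_\Gamma(K)=H$ for every non-trivial normal subgroup $K$ of $H$. Let $g\in\Gamma\setminus H$ and $d=|H:H\cap gHg^{-1}|$. Then $|H|\leq f(2d,0,1)$.
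\end{theorem}
\begin{proof}
We may assume that $\Gamma=\langle H,g\rangle$. The normal core of $H$ is trivial by hypothesis. So $\Gamma$ acts faithfully on the connected graph with vertex set $\Gamma/H$ and edges $\{\gamma H,\gamma gH\}$. Since $H$ is finite, $|H:H\cap g^{-1}Hg|=d$ as well, and the valency is at most $2d$.

An element $z$ of depth $0$ moves a neighbour of $o=H$. Hence $\gamma z\gamma^{-1}\notin H$ for some $\gamma$ with $|\gamma|=1$, and this conjugate normalises no non-trivial normal subgroup of $H$. So $\Gamma$ is $(0,1)$-rigid, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{corollary}[Sims conjecture]\label{cor:sims}
Let $\Gamma$ be a primitive permutation group on a finite or infinite set, with finite point stabilisers. If $\Gamma_x$ has an orbit of length $d$ other than $\{x\}$, then $|\Gamma_x|\leq f(2d,0,1)$.
\end{corollary}
\begin{proof}
The subgroup $\Gamma_x$ is maximal and has trivial normal core. It is therefore the normaliser of each of its non-trivial normal subgroups.
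\end{proof}

Recall that a sequence of closed subgroups $\Gamma_i$ of a second countable locally compact group $G$ converges to $G$ in the Chabauty topology if every element of $G$ is a limit of elements $g_i\in\Gamma_i$.

\begin{theorem}[no discrete approximation]\label{thm:zass}
Let $G$ be a compactly generated, totally disconnected, locally compact group that is neither discrete nor compact. Assume that every closed normal subgroup of $G$ is discrete or cocompact, as is the case when $G$ is topologically simple. Then $G$ is not a Chabauty limit of discrete subgroups.
\end{theorem}
\begin{proof}
For each compact open subgroup $U$, the set $G/U$ carries a connected, locally finite, $G$-invariant graph $X$. The kernel of the action is compact and normal, hence finite. After shrinking $U$, we may assume that $G$ is a closed subgroup of $\Aut(X)$. In particular $G$ is second countable, and it suffices to consider sequences.

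Suppose that discrete subgroups $\Gamma_i$ converge to $G$. For large $i$, the group $\Gamma_i$ can move $o$ to each of its neighbours, so it is vertex-transitive. For each $k$ it eventually contains an element of depth $k$, so the orders of the stabilisers tend to infinity. By Theorem~\ref{thm:main} there are integers $r_i\to\infty$ such that $\Gamma_i$ is not $(r_i,2r_i)$-rigid. Let the element $z_i$ and the subgroup $1\neq K_i\leq\Gamma_i^{[2r_i]}$ witness this.

By Lemma~\ref{lem:depth}, some $u_i=h_iz_ih_i^{-1}$ with $h_i\in\Gamma_i$ and $|h_i|\leq r_i$ has depth $0$. We may assume that $u_i\to u\neq1$. For each $k\leq r_i$, the element $u_i$ fixes a ball of radius $k$ whose centre is within distance $k$ of $o$. So $u$ fixes arbitrarily large balls, and its conjugates accumulate at the identity. The closure of the normal subgroup generated by $u$ is therefore cocompact. This normal subgroup thus has finitely many orbits on $X$, and some ball $B$ around $o$ meets all of them.

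It follows that finitely many conjugates $g_lug_l^{-1}$ generate a group $\Lambda$ such that $\Lambda B$ contains all neighbours of vertices of $B$. Choose $g_{l,i}\in\Gamma_i$ converging to $g_l$. For large $i$, the group $\Lambda_i$ generated by the elements $g_{l,i}u_ig_{l,i}^{-1}$ has the same property, so $\Lambda_iB=X$ by connectedness. For large $i$ we also have $|g_{l,i}h_i|\leq2r_i$, so that $\Lambda_i$ normalises $K_i$, and $K_i$ fixes $B$ pointwise. This forces $K_i=1$, a contradiction.
\end{proof}

Theorem~\ref{thm:zass} applies in particular to the universal groups in \cite{BDM21} that are non-discrete, simple, locally compact and compactly generated. This includes those with a compact open pro-$p$ subgroup, the case left open by \cite[Theorem~F]{CLB19}.

\begin{remark}
Rigidity is weaker than the conditions on local actions that appear in the Weiss conjecture and its generalisations; see \cite{PSV12}. Indeed, if the local action is semiprimitive, then the conjugates $gzg^{-1}$ with $|g|\leq2$ of an element of depth $1$ generate an edge-transitive group, so that $(1,2)$-rigidity holds.

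Corollary~\ref{cor:sims} needs the extra generality. For example, $\mathrm{PGL}_2(7)$ is primitive on $21$ points and induces the dihedral group of order $8$ on a suborbit of length $4$. That local action admits arbitrarily large finite stabilisers \cite[Theorem~4]{PSV12}.
\end{remark}

\end{document}
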